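# Hilbert irreducibility for the iterated towers of postcritically finite maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a postcritically finite rational function over a number field $K$. We prove that for a density-one set of base points $\alpha\in K$, the arboreal Galois group of $(f,\alpha)$ is the whole arithmetic iterated monodromy group of $f$. There is no hypothesis on the degree, the monodromy or the critical portrait. We also prove a Hilbert irreducibility theorem that holds simultaneously along an entire backward orbit of an arbitrary rational function of degree at least two. In particular, for a density-one set of $\alpha$, all the equations $f^n(x)=\alpha$ are irreducible. The results are unconditional.

## 1. Introduction

Let $K$ be a number field and let $f\in K(x)$ have degree $d\ge2$. Write $f^n$ for the $n$th iterate and $f^{-\infty}(a)=\bigcup_{n\ge0}f^{-n}(a)$. The postcritical set is
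$$P=\{f^n(c): n\ge1,\ c\text{ a critical point of }f\},$$
and $f$ is *postcritically finite* (PCF) if $P$ is finite. For $t$ transcendental and $\alpha\in K\setminus P$, put
$$A=\operatorname{Gal}\big(K(f^{-\infty}(t))/K(t)\big),\qquad A(\alpha)=\operatorname{Gal}\big(K(f^{-\infty}(\alpha))/K\big).$$
The arboreal Galois group $A(\alpha)$ embeds in $A$ as a decomposition group.

The dynamical analogue of Serre's open image theorem asks whether $[A:A(\alpha)]$ is finite outside certain degenerate cases; see [BGJT, Question 1.1]. A companion problem, descending from Odoni [Od] and stated in [Ad, §1], asks whether Hilbert's irreducibility theorem extends to the infinite tower, so that $A(\alpha)=A$ for many $\alpha$. Hilbert's theorem controls only finitely many levels at a time, and over general Hilbertian fields the extension to infinite towers can fail [DK, Go].

### Previous results

For PCF maps, the best general result is due to Benedetto, Ghioca, Juul and Tucker [BGJT]. If the geometric monodromy group of $f$ is a $p$-group, they prove that $A(\alpha)=A$ outside a thin set. This covers all quadratic PCF maps and extends the case $x^2-1$ of [ABCCF]. Their proof shows that the Frattini subgroup is open, so that one finite level decides surjectivity.

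Adams [Ad] extended this to maps whose geometric iterated monodromy group has open Frattini subgroup. She also showed that this hypothesis is restrictive, already among unicritical polynomials whose degree is not a prime power.

Beyond the Frattini method, surjectivity was known for particular families. Examples are $-2x^3+3x^2$ [BFHJY] and families of normalized Belyi maps [BEK], for which infinitely many base points were obtained. To our knowledge, for a general PCF map not even one base point with $[A:A(\alpha)]<\infty$ was known to exist.

### New results

Call a subset of $K$ *large* if it has the following three properties:

- it has density one in $K$, ordered by height;
- it has density one in $\mathcal O_K$, counted in dilates of a box;
- it contains a coset of a nonzero ideal of $\mathcal O_K$.

**Theorem A.** *Let $f\in K(x)$ be any PCF rational function of degree at least two. Then $A(\alpha)=A$ for a large set of $\alpha\in K$.*

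This settles the Hilbert irreducibility problem for all PCF maps over number fields. For each such map it answers the open image question, with index one, for $100\%$ of base points. It follows from the next two theorems.

**Theorem B.** *If $f$ is PCF, there is an integer $m=m(f,K)$ with the following property. If $\alpha\in K\setminus P$ and*
$$[K(f^{-m}(\beta)):K(\beta)]=[K(f^{-m}(t)):K(t)]\quad\text{for every }\beta\in f^{-\infty}(\alpha),$$
*then $A(\alpha)=A$.*

Given a finite Galois extension $L/K(t)$, say that $\beta\in\overline K$ is *inert in $L$* if the place $t=\beta$ of $K(t)$ is unramified in $L$ and has decomposition group $\operatorname{Gal}(L/K(t))$.

**Theorem C.** *Let $f\in K(x)$ have degree $d\ge2$, not necessarily PCF, and let $L/K(t)$ be a finite Galois extension. For a large set of $\alpha\in K$ the following holds: for every $n\ge0$, every $\beta\in f^{-n}(\alpha)$ has degree $d^n$ over $K$ and is inert in $L$.*

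Thus every rational function of degree at least two is stable at almost every base point. For polynomials, stable base points are easily obtained from Eisenstein's criterion. For rational functions, Jones and Levy [JL] prove eventual stability under a hypothesis on the reduction at a prime. Their general eventual stability conjecture has exceptions [TZ], and Theorem C shows that for each $f$ the exceptional base points have density zero.

We do not prove that the exceptional set in Theorem A is thin, as [BGJT] do in the $p$-group case. Nor do we prove finite index for every nondegenerate base point.

### Method

The strategy comes from Kadets [Ka], who constructed even-degree polynomials with Galois image the full automorphism group of the tree. He reduces surjectivity to a condition on discriminants together with maximality of the "tiny" extensions $K(f^{-1}(\beta))/K(\beta)$ at all vertices $\beta$. He then controls all tiny extensions at once by finitely many local conditions that reproduce themselves down the tree.

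Theorem B is a counterpart of his first step for the unknown group $A$. Its proof rests on a geometric result about orbits of normal subgroups (Proposition 4.4). Theorem C is a counterpart of his second step for a map that we are not free to choose. Our self-reproducing local conditions are congruences between $\alpha$ and preperiodic points.

## 2. Proof of Theorem C

### 2.1. Lifting cycles

We must lift a cycle modulo $p$ without enlarging the residue field, even when its multiplier is $1$. The valuation computation below is familiar from the study of periods under good reduction; compare [Si, Chapter 2].

**Lemma 2.1.** *Let $p$ be odd and let $F/\mathbb Q_p$ be finite and unramified. Let $g\in F(x)$ have good reduction and degree at least two. Every fixed point of $\bar g$ rational over the residue field lifts to a periodic point of $g$ defined over a totally ramified extension of $F$.*

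*Proof.* Move the fixed point to $0$, so that $g(z)=a+\lambda z+\cdots\in\mathcal O_F[[z]]$ with $p\mid a$. If $a=0$ we are done. If $\lambda\not\equiv1\pmod p$, use Hensel's lemma. Otherwise set
$$h(z)=g(z)-z\ \text{ if }v_p(a)=1,\qquad h(z)=\frac{g^p(z)-z}{g(z)-z}\ \text{ if }v_p(a)\ge2.$$
Then $h\in\mathcal O_F[[z]]$, because $g(z)-z$ divides each $g^{i+1}(z)-g^i(z)$.

In the second case, induction on the number of iterations gives
$$g^p(0)\equiv a(1+\lambda+\dots+\lambda^{p-1})\pmod{a^2}.$$
The sum in parentheses is congruent to $p$ modulo $p^2$, since $p$ is odd. So $v_p(h(0))=1$ in both cases. Also $\bar h\ne0$, since $\deg\bar g\ge2$.

By Weierstrass preparation, $h$ is a unit times an Eisenstein polynomial. Any root of that polynomial is the required periodic point. ∎

### 2.2. Frobenius classes at preperiodic points

A point inert in $L$ is inert in every Galois subextension. We may therefore enlarge $L$ and assume that it contains $f^{-1}(t)$.

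Let $k=L\cap\overline K$ and $\Delta=\operatorname{Gal}(L/k(t))$. Let $\pi:X\to\mathbb P^1_k$ be the corresponding geometrically connected $\Delta$-cover. Let $Z$ be the finite set consisting of $\infty$, the critical points of $f$, and the branch points of $\pi$. For algebraic $y\notin Z$, the action of $\operatorname{Gal}(\overline K/k(y))$ on $\pi^{-1}(y)$ defines a subgroup $\Delta_y\le\Delta$, up to conjugacy.

All but finitely many primes $\mathfrak q$ of $k$ are *good*, in the following sense:

1. $\mathfrak q$ is unramified over an odd rational prime.
2. $f$ has good reduction at $\mathfrak q$, and $\bar f$ is étale outside the reduction $\bar Z$.
3. Over the local ring at $\mathfrak q$, the cover $\pi$ extends to a finite étale $\Delta$-cover of the complement of the closure of $Z$, with geometrically connected special fibre.

Suppose $\mathfrak q$ is good, $F/k_{\mathfrak q}$ is finite, and $y\in F$ reduces outside $\bar Z$. Then the fibre over $y$ is unramified, and its Frobenius class in $\Delta$ depends only on $\bar y$ and the residue field of $F$.

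**Lemma 2.2.** *For every conjugacy class $C$ of $\Delta$ there is a preperiodic point $y_C\in\overline K$ whose forward orbit avoids $Z$ and for which $\Delta_{y_C}$ meets $C$.*

*Proof.* Fix a good prime $\mathfrak q$ with residue field $\mathbb F_q$. By the Chebotarev theorem for function fields [FJ], the number of points of $\mathbb F_{q^\ell}$ with Frobenius class $C$ is
$$\frac{|C|}{|\Delta|}q^\ell+O(q^{\ell/2}).$$
Take a large prime $\ell$, exceeding $d$ and the degrees of all points of $\bar Z$. Choose such a point $\bar y$ of exact degree $\ell$.

We always have $[\mathbb F_q(x):\mathbb F_q(\bar f(x))]\le d<\ell$. Hence every point in the forward orbit of $\bar y$ has degree $\ell$, and this orbit avoids $\bar Z$.

Choose $s$ such that $\bar f^s(\bar y)$ is periodic. Apply Lemma 2.1 to an iterate of $f$ over the unramified extension of $k_{\mathfrak q}$ of degree $\ell$. It lifts $\bar f^s(\bar y)$ to a periodic point $x$ in a local field $F$ with residue field $\mathbb F_{q^\ell}$. Since $\bar f^s$ is étale at $\bar y$, Hensel's lemma gives $y\in F$ reducing to $\bar y$ with $f^s(y)=x$.

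The point $y$ is preperiodic, hence algebraic, and its orbit avoids $Z$. Since $k(y)\subset F$ and the Frobenius of $F$ acts on the fibre through $C$, the group $\Delta_y$ meets $C$. ∎

### 2.3. The congruence conditions

Fix $y_C$ for each $C$, and let $O_C=\{f^n(y_C):n\ge0\}$, a finite set. Choose a finite Galois extension $E/K$ containing $k$ over which all points of $\pi^{-1}(y_C)$ are defined. Choose $\sigma\in\operatorname{Gal}(E/k(y_C))$ acting on this fibre through $C$.

By Chebotarev's theorem, there is a positive-density set $\mathcal P_C$ of primes $\mathfrak p$ of $K$ having an unramified prime $\mathfrak P$ of $E$ above them with Frobenius $\sigma$. Choose one such $\mathfrak P$ for each $\mathfrak p$. It gives an embedding $k(y_C)\subset K_{\mathfrak p}$. Discarding finitely many primes, we may assume that $\mathfrak P\cap k$ is good and that $O_C$ reduces outside $\bar Z$.

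Consider the following condition on $\alpha\in K$:

$(*)$ For every $C$ and every $z\in O_C$, there is $\mathfrak p\in\mathcal P_C$ such that $\alpha\equiv z\pmod{\mathfrak p}$ in $K_{\mathfrak p}$.

**The set of $\alpha$ satisfying $(*)$ is large.** There are finitely many pairs $(C,z)$. Choosing distinct primes for them, the Chinese remainder theorem gives a coset of an ideal on which $(*)$ holds.

For any finite set of primes, the elements of $K$ ordered by height equidistribute in $\prod\mathbb P^1(\mathcal O_K/\mathfrak p)$. This is Schanuel's theorem with congruence conditions [Pe]. So the $\alpha$ failing the condition for a given pair $(C,z)$ have upper density at most
$$\prod_{\mathfrak p\in\mathcal P}\Big(1-\frac1{N\mathfrak p+1}\Big)$$
for every finite $\mathcal P\subset\mathcal P_C$. These products tend to zero, since $\sum_{\mathfrak p\in\mathcal P_C}1/N\mathfrak p$ diverges. The same argument applies in $\mathcal O_K$, with factors $1-1/N\mathfrak p$.

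**Condition $(*)$ implies the conclusion of Theorem C.** Fix $n\ge0$ and a class $C$, and take the prime $\mathfrak p$ supplied by $(*)$ for $z=f^n(y_C)$. Since $\bar f^n$ is étale at $\bar y_C$, Hensel's lemma gives $\beta\in K_{\mathfrak p}$ with
$$f^n(\beta)=\alpha,\qquad \beta\equiv y_C\pmod{\mathfrak p}.$$
Thus for every $n$ and $C$, some $\beta\in f^{-n}(\alpha)$ lies outside $Z$ and has $\Delta_\beta\cap C\ne\emptyset$.

We now show by induction that $f^{-n}(\alpha)$ consists of $d^n$ points conjugate over $k$. This is clear for $n=0$. If it holds for $n$, then all $\beta\in f^{-n}(\alpha)$ lie outside $Z$, and the groups $\Delta_\beta$ are conjugate. Each of them therefore meets every conjugacy class of $\Delta$. By Jordan's theorem, $\Delta_\beta=\Delta$. Since $\pi$ factors through $f$, the $d$ points of $f^{-1}(\beta)$ are conjugate over $k(\beta)$. This completes the induction.

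It follows that $[K(\beta):K]=[k(\beta):k]=d^n$, and hence $[k(\beta):K(\beta)]=[k:K]$. A place of $L$ above $\beta$ therefore has residue degree $|\Delta|\,[k:K]=[L:K(t)]$. So $\beta$ is inert in $L$. ∎

## 3. Notation for PCF maps

From now on $f$ is PCF. Let $T$ be the rooted $d$-ary tree of iterated preimages of $t$. Let $T_v$ be the subtree rooted at a vertex $v$, and let $\partial T$ be the compact space of rays $\xi=(t=v_0,v_1,v_2,\dots)$. A vertex or ray used as a subscript on a group denotes its stabilizer. We write $\operatorname{St}(n)\trianglelefteq A$ for the pointwise stabilizer of level $n$, and $e_g(x)$ for the local degree of a map $g$ at $x$.

The geometric group
$$G=\operatorname{Gal}(\overline K(T)/\overline K(t))$$
is a closed normal subgroup of $A$. It is transitive on each level, hence on $\partial T$. The extension $\overline K(T)/\overline K(t)$ is unramified outside $P$. By Riemann's existence theorem, $G$ is topologically generated by elements $\gamma_z$, $z\in P$, with product $1$, where $\gamma_z$ generates an inertia group $I_z$ over $z$. The $I_z$-orbits on level $n$ correspond to the points $x\in f^{-n}(z)$ and have sizes $e_{f^n}(x)$.

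**Self-similarity.** For $H\le A$, let $H^v$ be the group induced by $H_v$ on $T_v$. By Galois theory,
$$A^v=\operatorname{Gal}(K(T_v)/K(v)),\qquad G^v=\operatorname{Gal}(\overline K(T_v)/\overline K(v)).$$
Since $v$ is transcendental, the substitution $t\mapsto v$ gives an isomorphism $(A,G,T)\cong(A^v,G^v,T_v)$.

**Smallness.** A profinite group is *small* if it has finitely many open subgroups of each index. The group $A$ is small; see [BGJT, §§2–3]. Indeed, $G$ is finitely generated, and $A/G$ is the Galois group of an extension of $K$ unramified outside finitely many primes, so it is small by Hermite's theorem. An extension of a small group by a small group is small. Open subgroups and quotients of small groups are also small.

## 4. Orbits of normal subgroups

Throughout this section, **assume that $G$ is not virtually abelian**.

### 4.1. Riemann–Hurwitz in the limit

Call a subgroup of $G$ *peripheral* if it is open in a conjugate of some $I_z$. Say that a closed subgroup $U\le G$ has *bounded genus* if the fixed fields of the open subgroups containing $U$ have bounded genus.

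For example, $G_\xi$ has bounded genus. By compactness, any open subgroup containing it contains some $G_{v_n}$, whose fixed field is $\overline K(v_n)$.

Give $G/U$ its invariant probability measure and put
$$\kappa(U)=\sum_{z\in P}\int_{G/U}\frac{dx}{|I_zx|},\qquad\text{where }1/\infty=0.$$

**Lemma 4.1.** *Let $U'\le U$ be closed subgroups of infinite index in $G$, and suppose $U'$ has bounded genus.*

*(a) $\kappa(U')=\kappa(U)=|P|-2$.*

*(b) If a peripheral subgroup fixes an open set $O\subset G/U$ pointwise, then it fixes the preimage of $O$ in $G/U'$ pointwise.*

*Proof.* Let $V$ be an open subgroup whose fixed field has genus $g$. Then $[G:V]\kappa(V)$ is the number of points above $P$ on the corresponding curve. By Riemann–Hurwitz,
$$\kappa(V)=|P|-2+\frac{2-2g}{[G:V]}.$$
Let $V$ decrease to $U$ or to $U'$. The integrands decrease pointwise to the limiting integrand, which proves (a).

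For $x\in G/U'$ with image $\bar x\in G/U$, we have $|I_zx|\ge|I_z\bar x|$. By (a), equality holds for almost every $x$. By translation, the same is true for any conjugate $I$ of $I_z$.

Let $J$ be open in $I$ and fix $O$ pointwise. For $\bar x\in O$ the orbit $I\bar x$ is finite. So for almost every $x$ above $O$, the points $x$ and $\bar x$ have the same stabilizer in $I$, and $J$ fixes $x$. The fixed set of $J$ is closed, and nonempty open sets have positive measure. This proves (b). ∎

### 4.2. Inertia that is trivial near a ray

For $\xi=(v_n)\in\partial T$, let $\Gamma_\xi$ be the closed subgroup generated by the peripheral subgroups that fix some neighbourhood of $\xi$ pointwise. Then $g\Gamma_\xi g^{-1}=\Gamma_{g\xi}$ for $g\in G$, and in particular $\Gamma_\xi\trianglelefteq G_\xi$. The elements of $\Gamma_\xi$ that act trivially near $\xi$ are dense in $\Gamma_\xi$.

Let $F_\xi=\bigcup_n\overline K(v_n)$ be the fixed field of $G_\xi$, and let $F_\xi^*\supset F_\xi$ be the fixed field of $\Gamma_\xi$. Call $z\in P$ *exceptional* if $f^{-\infty}(z)\subset P$.

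The orbifold argument in the next lemma is related to those in [Pa] and [Ad, §3].

**Lemma 4.2.**

*(a) For every $n$, the extension $F_\xi^*/\overline K(v_n)$ is unramified at the places $v_n=x$ with $x\notin P$.*

*(b) The index $b=[G_\xi:\Gamma_\xi]$ is finite. Every finite subextension of $F_\xi^*/\overline K(t)$ has genus zero.*

*(c) There is at most one exceptional point, and it is totally ramified in $F_\xi^*/\overline K(t)$.*

*Proof.* (a) An inertia group of $\overline K(T)/\overline K(v_n)$ over $x\notin P$ is the intersection of $G_{v_n}$ with an inertia group of $G$. So it is trivial or peripheral. It acts trivially on $T_{v_n}$, because $\overline K(T_{v_n})/\overline K(v_n)$ is unramified at $x$. Hence it lies in $\Gamma_\xi$.

(b) For $z\in P$ put
$$\mu(z)=\gcd\{e_{f^k}(x):k\ge1,\ x\in f^{-k}(z)\setminus P\},$$
with $\mu(z)=\infty$ if $z$ is exceptional. We claim that
$$\chi:=2-\sum_{z\in P}\Big(1-\frac1{\mu(z)}\Big)>0.$$

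If $j<\mu(z)$, at most $|P|$ of the $I_z$-orbits on level $k$ have size at most $j$. So the rays $\eta$ with $|I_z\eta|\le j$ have measure at most $j|P|d^{-k}$, for every $k$. Thus $|I_z\eta|\ge\mu(z)$ almost everywhere. Lemma 4.1(a) gives
$$|P|-2=\kappa(G_\xi)\le\sum_{z\in P}1/\mu(z),$$
that is, $\chi\ge0$.

Suppose $\chi=0$. Then $|I_z\eta|=\mu(z)$ almost everywhere, so $\gamma_z^{\mu(z)}=1$ whenever $\mu(z)$ is finite. The values $\mu(z)>1$ form one of the Euclidean signatures
$$(\infty,\infty),\ (2,2,\infty),\ (3,3,3),\ (2,4,4),\ (2,3,6),\ (2,2,2,2).$$
The corresponding orbifold groups are virtually abelian, and one of them has dense image in $G$. This contradicts our assumption and proves the claim.

Now let $E\subset F_\xi^*$ be a finite Galois extension of some $\overline K(v_n)$, with ramification index $e_z$ over $z\in P$. Let $x\in f^{-k}(z)\setminus P$. By (a), a place of $E(v_{n+k})$ above $v_{n+k}=x$ has ramification index $e_{f^k}(x)$ over $\overline K(v_n)$. Hence $e_z$ divides $e_{f^k}(x)$, and so $e_z\le\mu(z)$. By (a) and Riemann–Hurwitz,
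$$2-2g_E\ge[E:\overline K(v_n)]\,\chi.$$
Thus $g_E=0$ and $[E:\overline K(v_n)]\le2/\chi$. Since $F_\xi^*/F_\xi$ is Galois, every finite subset of $F_\xi^*$ lies in such an $E$, for some $n$. This proves (b).

(c) Let $z$ be exceptional. Since $\chi>0$, no other point is exceptional, and at most one other point has $\mu>1$. Preimages of $z$ are exceptional, so $f^{-1}(z)=\{z\}$. Each extension $E/\overline K(v_n)$ as above is branched over at most $z$ and one other point, so it is totally ramified over $z$. The same holds for $\overline K(v_n)/\overline K(t)$. ∎

**Lemma 4.3.** *If $\Gamma_\xi=\Gamma_\eta$, then $\xi=\eta$.*

*Proof.* Let $\Sigma$ be the normalizer of $\Gamma_\xi$ in $G$. It preserves the field $F_\xi^*$. Since $G$ is transitive on rays, we must show that $\Sigma$ fixes $\xi$. Suppose it does not.

*Step 1: $|\Sigma v_n|\to\infty$.* Fix $v=v_n$, and let $\Gamma'\le(G^v)_\xi$ be the analogue of $\Gamma_\xi$ for $(G^v,T_v)$. A peripheral subgroup fixing a neighbourhood of $\xi$ restricts to a trivial or peripheral subgroup of $G^v$. So the surjection $G_\xi\to(G^v)_\xi$ maps $\Gamma_\xi$ into $\Gamma'$. Both subgroups have index $b$, so $\Gamma_\xi$ is the full preimage of $\Gamma'$ in $G_v$.

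By self-similarity, some element of $G^v$ normalizes $\Gamma'$ and moves $\xi$. Any lift of it lies in $\Sigma$, fixes $v_n$, and moves $\xi$. As $n$ is arbitrary, $\Sigma\xi$ is infinite.

*Step 2: some nonexceptional $z\in P$ has infinite $I_z$.* Let $X_n$ be the curve with function field $\overline K(\Sigma v_n)\subset F_\xi^*$. It has genus zero. The group $\Sigma$ acts on it through a finite group $\Sigma_n\subset\operatorname{PGL}_2(\overline K)$, and $|\Sigma_n|\to\infty$.

By the classification of finite subgroups of $\operatorname{PGL}_2$, the group $\Sigma_n$ has a cyclic subgroup whose order tends to infinity. At its two fixed points, the invariant map $t:X_n\to\mathbb P^1$ has ramification index at least that order. For large $n$, both points therefore lie above points $z\in P$ with $I_z$ infinite. By Lemma 4.2(c), at most one of the two lies above an exceptional point.

*Step 3: small sets distinguished by ramification.* Take $z$ from Step 2. The numbers $e_{f^k}(x)$, for $k\ge1$ and $x\in f^{-k}(z)$, are unbounded. So some orbit segment ending at $z$ visits a critical point twice, and $z$ lies on a cycle containing a critical point. Let $q$ be its period, and put $h=f^q$ and $e=e_h(z)>1$.

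On $h^{-\infty}(z)\setminus P$ define
$$\rho(x)=e_{h^a}(x)\,e^{-a},\qquad\text{for any }a\text{ with }h^a(x)=z.$$
This does not depend on $a$. For the least such $a$, the points $x,h(x),\dots,h^{a-1}(x)$ are distinct. So $e_{h^a}(x)$ is at most the product of the local degrees of $h$ at all its critical points. Hence the value $\rho(x)$ bounds the least $a$, and $\rho$ has finite fibres.

The domain of $\rho$ is infinite, because $z$ is nonexceptional and a point outside $P$ has $d^j$ preimages under $f^j$, all outside $P$. Fix $r=3(|P|+1)$ distinct nonempty fibres $Z_1,\dots,Z_r$ of $\rho$.

*Step 4: counting coincidences.* Take $n=aq$ so large that $h^a(Z_i)=\{z\}$ for all $i$. Let $\pi:X_n\to\mathbb P^1$ be the function $v_n$, and let $D=\deg\pi$. Then $t=h^a\circ\pi$, and $\pi$ is unramified outside $P$ by Lemma 4.2(a). Put
$$Y_i=\Sigma_n\cdot\pi^{-1}(Z_i),\qquad Y=\bigcup_iY_i.$$
At every point of $Y_i$, the function $t$ takes the value $z$ with ramification index $\rho(Z_i)e^a$. So the $Y_i$ are disjoint and $\pi(Y_i)\subset Z_i\cup P$. In particular,
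$$D|Z_i|\le|Y_i|\le D(|Z_i|+|P|),$$
and $|Y|\le cD$ with $c$ independent of $n$.

Let $\mathcal E$ be the average over $\tau\in\Sigma_n$ of $\#\{y\in Y:\pi(\tau y)=\pi(y)\}$. By Cauchy–Schwarz, a $\Sigma_n$-orbit $O\subset Y$ contributes
$$\frac1{|O|}\sum_x|O\cap\pi^{-1}(x)|^2\ \ge\ \frac{|O|}{|\pi(O)|}$$
to $\mathcal E$. Therefore
$$\mathcal E\ge\sum_{i=1}^r\frac{|Y_i|}{|Z_i|+|P|}\ge\frac{rD}{1+|P|}=3D.$$

On the other hand, two distinct maps of degree $D$ to $\mathbb P^1$ agree at no more than $2D$ points. The proportion of $\tau$ with $\pi\circ\tau=\pi$ is $1/|\Sigma v_n|$. Hence
$$\mathcal E\le2D+\frac{cD}{|\Sigma v_n|}.$$
By Step 1, the two bounds are contradictory for large $n$. ∎

### 4.3. The orbit dichotomy

**Proposition 4.4.** *Let $S$ be an open normal subgroup of $A$, and let $N$ be a closed normal subgroup of $S$. Every $N$-orbit in $\partial T$ is either a single point or open.*

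*Proof.* Let $B=N\xi$, with $\xi=(v_n)$.

*Suppose $B$ is finite.* Let $\eta=(w_n)\in B$. Both $S_{v_n}$ and $S_{w_n}$ preserve the set $Nv_n=Nw_n$, which has at most $|B|$ elements. So $\overline K(v_n,w_n)$ has degree at most $[A:S]\,|B|$ over each of $\overline K(v_n)$ and $\overline K(w_n)$. It is thus the function field of a curve of bounded bidegree in $\mathbb P^1\times\mathbb P^1$, and its genus is bounded. Consequently $U'=G_\xi\cap G_\eta$ has bounded genus.

By Lemma 4.1(b), a peripheral subgroup that is trivial near $\xi$ is trivial near the base point of $G/U'$. The projection $G/U'\to G/G_\eta$ is open, so that subgroup is trivial near $\eta$. By symmetry $\Gamma_\xi=\Gamma_\eta$, and Lemma 4.3 gives $\eta=\xi$.

*Suppose $B$ is infinite.* Being compact and homogeneous, $B$ has no isolated points. Put
$$B'=\bigcap_{g\in\Gamma_\xi}gB.$$
The open subgroup $\Gamma_\xi\cap S$ of $\Gamma_\xi$ preserves $B$. Its finitely many cosets have representatives acting trivially near $\xi$. Hence $B'$ and $B$ coincide near $\xi$.

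Let $U$ be the setwise stabilizer of $B'$ in $G$. It is closed and contains $\Gamma_\xi$. Since $(S\cap G)\xi$ is open, there is $s\in S\cap G$ with $s\xi\in B'\setminus\{\xi\}$. For $g\in\Gamma_\xi$, the set $gB$ is an orbit of the normal subgroup $gNg^{-1}$ of $S$, and it contains both $\xi$ and $s\xi$. So $s$ preserves each $gB$, and $s\in U$.

Assume that $U$ has infinite index. By Lemma 4.2(b), $\Gamma_\xi$ has bounded genus. Let $J$ be peripheral and trivial near $\xi$. Lemma 4.1(b), applied to $\Gamma_\xi\le G_\xi$, shows that $J$ is trivial near the base point of $G/\Gamma_\xi$. Hence it is trivial near the base point of $G/U$. The same lemma, applied to $\Gamma_\xi\le U$, shows that $J$ is trivial near $u\Gamma_\xi$, and so near $u\xi$, for every $u\in U$.

Thus $\Gamma_\xi\le u\Gamma_\xi u^{-1}$ for all $u\in U$, so $U$ normalizes $\Gamma_\xi$. Then $\Gamma_{s\xi}=\Gamma_\xi$, contradicting Lemma 4.3.

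Therefore $U$ is open. The orbit $B$ contains the open set $U\xi$, so $B$ is open. ∎

## 5. Maximal subgroups

We no longer assume that $G$ is not virtually abelian.

Suppose a group $D$ acts on a group $B$. A *$D$-section* of $B$ is a $D$-equivariant quotient of a $D$-invariant subgroup of $B$. A nontrivial group with $D$-action is *$D$-simple* if it has no proper nontrivial $D$-invariant normal subgroup. A *chief factor* of a profinite group $S$ is a finite $S$-simple quotient $X/Y$ of closed normal subgroups.

We use two standard facts. First, a nontrivial normal subgroup of a primitive permutation group is transitive. So the index of a maximal open subgroup $M$ is at most the order of a chief factor lying above the core of $M$. Second, a chief factor is a direct power of a simple group, so all its subnormal subgroups are normal.

**Lemma 5.1.** *If $D$ acts on $B_1,\dots,B_s$, then any $D$-simple $D$-section $W$ of $B_1\times\dots\times B_s$ is a $D$-section of some $B_i$.*

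*Proof.* Let $\phi:X\to W$ exhibit the section, and let $X_i\le X$ consist of the elements whose first $i$ coordinates are trivial. Each $\phi(X_i)$ is $1$ or $W$. For the first $i$ with $\phi(X_i)=1$, the group $W$ is a quotient of $X_{i-1}/X_i$, which embeds in $B_i$. ∎

**Lemma 5.2.** *Let $U$ be a small profinite group. The finite quotients of $U$ that are sections of some direct power of the symmetric group $\mathfrak S_d$ have bounded order.*

*Proof.* Let $Q$ be such a quotient, and write it as a quotient of $R\le\mathfrak S_d^{\,n}$. By Lemma 5.1 with $D=R$, the chief factors of $Q$ have order at most $d!$. So the maximal subgroups of $Q$ have index at most $d!$.

Since $U$ is small, the Frattini quotient of $Q$ has bounded order. Hence $Q$ is generated by $s$ elements, with $s$ depending only on $U$ and $d$. We may take $R$ to be generated by $s$ elements as well. There are at most $(d!)^s$ homomorphisms $R\to\mathfrak S_d$, and they separate the elements of $R$. Thus $|Q|\le(d!)^{(d!)^s}$. ∎

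**Lemma 5.3.** *Let a small profinite group $S$ act faithfully and continuously on a rooted tree in which each vertex has at most $d$ children. Let $N\trianglelefteq S$ be closed, with at most $c$ orbits on every level. Then the chief factors of $S$ on which $N$ acts by inner automorphisms have bounded order.*

*Proof.* Let $W=X/Y$ be such a chief factor. Let $X_i$ be the subgroup of $X$ fixing level $i$ and all earlier levels pointwise. There is a last $i$ for which $X_i$ maps onto $W$, and then $X_{i+1}$ maps trivially.

For a vertex $u$ of level at most $i$, let $B_u$ be the product, over the level-$i$ vertices $v$ of the subtree rooted at $u$, of the symmetric groups on the children of $v$. If $u_0$ is the root, then $X_i/X_{i+1}$ embeds equivariantly in $B_{u_0}$. So $W$ is an $S$-section of $B_{u_0}$.

Start with $D_0=S$ and $W_0=W$. We construct a path $u_0,\dots,u_i$, subgroups $D_j\le S_{u_j}$, and nontrivial $D_j$-invariant subgroups $W_j\trianglelefteq W$, such that $W_j$ is a $D_j$-section of $B_{u_j}$.

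Given these for $j<i$, let $D_{j+1}$ be the subgroup of $D_j$ fixing every child of $u_j$. Let $W_{j+1}\le W_j$ be a minimal nontrivial $D_{j+1}$-invariant normal subgroup of $W$. It is $D_{j+1}$-simple, and it is a $D_{j+1}$-section of $B_{u_j}=\prod_wB_w$, where $w$ runs over the children of $u_j$. Lemma 5.1 supplies a suitable child $u_{j+1}$.

At the end, $|W_i|\le d!$. Both $D_i$ and $N$ preserve $W_i$, the latter because it acts by inner automorphisms. The $S$-conjugates of $W_i$ are normal in $W$ and generate it. Hence
$$|W|\le(d!)^{[S:D_iN]}.$$

It remains to bound this index. The subgroup $U=S_{u_i}N$ has index at most $c$, so there are finitely many possibilities for $U$. The group $D_i$ is the kernel of the action of $S_{u_i}$ on the children of $u_0,\dots,u_{i-1}$. So $D_iN\trianglelefteq U$, and $U/D_iN$ is a section of $\mathfrak S_d^{\,i}$. Lemma 5.2 bounds its order independently of $W$. ∎

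**Corollary 5.4.** *(a) The maximal open subgroups of $A$ containing $G$ have bounded index.*

*(b) If $G$ is virtually abelian, all maximal open subgroups of $A$ have bounded index.*

*Proof.* For (a), apply Lemma 5.3 with $S=A$ and $N=G$, which centralizes every chief factor of $A/G$.

For (b), since $G$ is finitely generated, it has an open abelian subgroup $N$ that is normal in $A$. This subgroup has at most $[G:N]$ orbits on each level. An abelian normal subgroup centralizes every chief factor, so Lemma 5.3 bounds all chief factors of $A$. ∎

Let $w_1,\dots,w_d$ be the vertices of level one, and put $S=\operatorname{St}(1)$. Let $R_j\trianglelefteq S$ be the subgroup acting trivially on $T_{w_j}$. Then $R_1\cap\dots\cap R_d=1$.

**Proposition 5.5.** *If $G$ is not virtually abelian, the maximal open subgroups of $S$ containing none of the $R_j$ have bounded index.*

*Proof.* Let $M$ be such a subgroup, and let $\phi$ be the primitive permutation representation of $S$ on $S/M$. Each $\phi(R_j)$ is nontrivial. Choose the least $k$ with $\phi(R_1\cap\dots\cap R_k)=1$, so $k\ge2$.

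The group $W=\phi(R_k)$ is transitive and commutes with the transitive group $\phi(R_1\cap\dots\cap R_{k-1})$. Hence $W$ is regular. It follows that $|W|=[S:M]$ and that $W$ is a minimal normal subgroup of $\phi(S)$. The group $N=R_k$ acts on $W$ by inner automorphisms.

Let $\Omega_1,\dots,\Omega_s$ be the finitely many $S$-orbits in $\partial T$. Let $N_i\le N$ be the subgroup acting trivially on $\Omega_1\cup\dots\cup\Omega_i$, so that $N_0=N$ and $N_s=1$. Each $\phi(N_i)$ is $1$ or $W$. For the first $i$ with $\phi(N_i)=1$, the group $W$ is an $S$-equivariant quotient of $N_{i-1}/N_i$. So $W$ is a chief factor of the group $S|_{\Omega_i}$ induced on $\Omega_i$, and $N$ acts nontrivially on $\Omega_i$.

The group $S$ permutes the $N$-orbits in $\Omega_i$ transitively. By Proposition 4.4 they are all open, so they are finite in number. Apply Lemma 5.3 to $S|_{\Omega_i}$ and the image of $N$, acting on the union of the rays in $\Omega_i$. This bounds $|W|$ in terms of the pair $(k,i)$, and there are finitely many such pairs. ∎

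**Theorem 5.6.** *There is an integer $m$ with the following property. Let $H\le A$ be closed. Suppose that for every vertex $v$, the groups $H^v$ and $A^v$ induce the same group on the first $m$ levels of $T_v$. Then $H=A$.*

*Proof.* Choose $c$ exceeding the bounds in Corollary 5.4. If $G$ is not virtually abelian, also let $c$ exceed $(d!)^3$, the number $b$ of Lemma 4.2, and $d!$ times the bound in Proposition 5.5. Since $A$ is small, we can choose $m\ge1$ such that $\operatorname{St}(m)$ lies in every open subgroup of $A$ of index at most $c$.

Suppose $H$ satisfies the hypothesis and $H\ne A$. Choose a proper open subgroup $M\supset H$. It also satisfies the hypothesis. By self-similarity and the choice of $m$:

$(\dagger)$ No $M^v$ lies in a proper open subgroup of $A^v$ of index at most $c$.

If $G$ is virtually abelian, this contradicts Corollary 5.4(b). Assume from now on that it is not.

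*Step 1: every ray contains a vertex $v$ with $M^v=A^v$.* Let $\xi=(v_n)$ be a ray, and let $U\le M$ be an open normal subgroup of $G$. Let $Q_n$ be the kernel of $G_{v_n}\to G^{v_n}$.

The groups $Q_n$ increase, and their union contains a dense subgroup of $\Gamma_\xi$. The groups $G_{v_n}$ decrease to $G_\xi$. So for $n$ large we have $\Gamma_\xi\subset UQ_n$ and $G_{v_n}\subset UG_\xi$. Writing $v=v_n$ and intersecting with $G_v$ gives
$$\Gamma_\xi\subset U_vQ_n,\qquad G_v=U_vG_\xi.$$
Hence
$$[G^v:U^v]=[G_v:U_vQ_n]\le[G_\xi:\Gamma_\xi]=b.$$
By Corollary 5.4(a) and $(\dagger)$, we have $M^vG^v=A^v$. Therefore $[A^v:M^v]\le b$, and $(\dagger)$ gives $M^v=A^v$.

*Step 2: reduction to the first level.* The vertices $v$ with $M^v\ne A^v$ form a rooted subtree, since equality at a vertex implies equality at its descendants. By Step 1 this subtree contains no ray, so it has a vertex $v$ none of whose children belongs to it. Replacing $(A,M)$ by $(A^v,M^v)$, we may assume that
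$$M\ne A,\qquad M\operatorname{St}(m)=A,\qquad M^{w_j}=A^{w_j}\quad(1\le j\le d).$$

*Step 3: the contradiction.* Put $M_0=M\cap S$. Since $\operatorname{St}(m)\le S$, we have $M_0\operatorname{St}(m)=S$. Also $M_0\ne S$, since otherwise $M\supset\operatorname{St}(m)$ and $M=A$.

Let $\widetilde R_j$ be the kernel of $A_{w_j}\to A^{w_j}$. Then $M_{w_j}\widetilde R_j=A_{w_j}$. Both $[M_{w_j}:M_0]$ and $[\widetilde R_j:R_j]$ are at most $d!$, so
$$[A:M_0R_j]\le d\,(d!)^2\le c.$$
Thus $M_0R_j$ contains $\operatorname{St}(m)$, and hence $M_0R_j=S$ for every $j$.

Let $M_1$ be a maximal open subgroup of $S$ containing $M_0$. It contains none of the $R_j$, so $[A:M_1]\le c$ by Proposition 5.5. Then $M_1\supset M_0\operatorname{St}(m)=S$, a contradiction. ∎

## 6. Proofs of Theorems A and B

*Proof of Theorem B.* Take $m$ from Theorem 5.6. Choose a place of $K(T)$ above $t=\alpha$, and let $H\le A$ be its decomposition group. Since $\alpha\notin P$, the place is unramified. Reduction identifies level $n$ of $T$ with $f^{-n}(\alpha)$, and identifies $H$ with $A(\alpha)$.

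If a vertex $v$ reduces to $\beta$, then $H^v$ is a decomposition group of $K(T_v)/K(v)$ at the place $v=\beta$. So the group it induces on the first $m$ levels of $T_v$ has order $[K(f^{-m}(\beta)):K(\beta)]$. The group induced there by $A^v$ has order $[K(f^{-m}(t)):K(t)]$. By hypothesis these orders agree for every $v$, and Theorem 5.6 gives $H=A$. ∎

*Proof of Theorem A.* Take $m$ from Theorem B and apply Theorem C to $L=K(f^{-m}(t))$. For $\alpha$ in the resulting large set, $f^{-n}(\alpha)$ has $d^n$ elements for every $n$, so $\alpha\notin P$. Every $\beta\in f^{-\infty}(\alpha)$ is inert in $L$, which gives the hypothesis of Theorem B. Hence $A(\alpha)=A$. ∎
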